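\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\man}{\mathcal{X}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\dimh}{\dim_{\mathrm{Haus}}}
\newcommand{\dimm}{\overline{\dim}_{\mathrm{Mink}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\title{Dimension of nodal loops for fractional Gaussian fields:\\ a disproof of the Kondev--Henley conjecture}
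\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f^s=\sum_{\lambda_j>0}\lambda_j^{-s/2}\xi_je_j$ be the fractional Gaussian field on a closed Riemannian surface, with Hurst exponent $H=s-1\in(0,1)$. In 1995, Kondev and Henley conjectured that the contour loops of a Gaussian surface with exponent $H$ have dimension $(3-H)/2$. We show that this is false. If $H$ is close enough to $1$, then almost surely each component of the zero set of $f^s$ is a point or a Jordan curve, and every one of these curves has Hausdorff dimension
\[
2-H-(2+o(1))\,\frac{1-H}{|\ln(1-H)|}\qquad\text{as }H\to1 .
\]
The same exponent governs the macroscopic nodal lines of the cut-off fields $f^s_L$ and the contours of planar fractional Brownian motion. For every $H\in(0,1)$, we also show that the non-trivial nodal components have dimension strictly less than $2-H$.
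\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setting and main results}

This paper is about the size of a single \textbf{nodal component} of a random sum of Laplace eigenfunctions. The number and topology of such components were studied by Nazarov and Sodin \cite{ns09,ns16} and by Gayet and Welschinger \cite{gw}. Rivera \cite{riv} counted them for cut-off fractional Gaussian fields, up to the exponent at which the field is log-correlated. Beyond that exponent the fields converge to a continuous function. On a surface, and until it becomes differentiable, this function looks locally like the fractional Brownian landscape of Mandelbrot \cite{man}, with a Hurst exponent $H\in(0,1)$.

A full level set of such a landscape has dimension $2-H$ \cite{adler}. Finding the dimension of one of its components is a basic problem of statistical topography. Isichenko and Kalda \cite{ik} proposed the value $(10-3H)/7$. Kondev and Henley \cite{kh} (see also \cite{khs}) later conjectured that it is
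\begin{equation}\label{e.kh}
\frac{3-H}{2}\, .
\end{equation}
This became the accepted prediction. It has been supported by further heuristics \cite{schwartz} and by simulations \cite{khs,mk}, and it is right at both ends. It gives $1$ for $H=1$, and for $H=0$ it gives the dimension $3/2$ of the level lines of the Gaussian free field \cite{ss,beffara}. We know of no rigorous result on this dimension for $0<H<1$ beyond the trivial bounds $1$ and $2-H$. The closest ones concern the Brownian sheet, which is not isotropic and is locally a sum of two one-parameter Brownian motions. For that field, Kendall \cite{kendall} showed that the contour through a fixed point is trivial, Mountford \cite{mountford} bounded the dimension of the boundary of a nodal domain, and Dalang and Mountford \cite{dm} computed it. Here we determine the dimension to second order as $H\to1$. Already the first order term disagrees with \eqref{e.kh}.

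Let $(\man,g)$ be a closed connected Riemannian surface. Let $(e_j)_j$ be a real orthonormal basis of eigenfunctions of its Laplacian $\Delta$, with eigenvalues $\lambda_j\geq0$, and let $(\xi_j)_j$ be independent standard normals. For $s=1+H$ with $H\in(0,1)$, set
\[
f^s_L=\sum_{0<\lambda_j\leq L}\lambda_j^{-s/2}\xi_je_j\, ,\qquad f^s=\lim_{L\to\infty}f^s_L\, ,\qquad Z=\{f^s=0\}\, .
\]
The limit is almost surely uniform (Lemma \ref{l.cutoff}), and $f^s$ is the \textbf{fractional Gaussian field} on $\man$; see \cite{lssw} for a survey. Throughout the paper,
\[
\eps=1-H\, ,\qquad\Lambda=\ln(1/\eps)\, ,\qquad D(\alpha)=2-H-\alpha\,\frac{\eps}{\Lambda}\, .
\]
A \textbf{continuum} is a compact connected set with more than one point. We write $\calN(A,\rho)$ for the least number of discs of radius $\rho$ that cover $A$, and $\dimh$, $\dimm$ for the Hausdorff and upper Minkowski dimensions.

\begin{theorem}\label{t.main}
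For each $\delta>0$ there exists $H_0=H_0(\delta)<1$ such that, for each $H\in(H_0,1)$, the following holds almost surely. Each connected component of $Z$ is a point or a Jordan curve, and each continuum $\calC\subset Z$ satisfies
\begin{equation}\label{e.main}
D(2+\delta)\leq\dimh\calC\leq\dimm\,\calC\leq D(2-\delta)\, .
\end{equation}
\end{theorem}

Since $f^s$ takes both signs, $Z$ separates $\man$, so Jordan curves do occur. Moreover,
\[
D(\alpha)-\frac{3-H}{2}=\eps\left(\frac12-\frac{\alpha}{\Lambda}\right).
\]
Hence, \emph{for all $H$ close enough to $1$, every nodal loop has dimension strictly larger than the Kondev--Henley value.} The prediction of \cite{ik} fails as well.

In the physics literature the dimension is defined by measuring loops in the presence of a short-distance cut-off. The next result shows that this gives the same answer.

\begin{theorem}\label{t.cutoff}
For each $\delta>0$ there exists $H_0<1$ such that, for each $H\in(H_0,1)$, the following holds almost surely. For each $r>0$ and all large enough $L$, each nodal component $\calC$ of $f^s_L$ of diameter at least $r$ satisfies
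\[
L^{D(2+\delta)/2}\leq\calN\big(\calC,L^{-1/2}\big)\leq L^{D(2-\delta)/2}
\]
and has length at least $L^{(D(2+\delta)-1)/2}$.
\end{theorem}

Our last result holds for all Hurst exponents. It says that loops never carry the full dimension of a level set.

\begin{theorem}\label{t.allH}
For each $H\in(0,1)$ there exists $\zeta(H)>0$ such that, almost surely, the union of all continua contained in $Z$ has Hausdorff dimension at most $2-H-\zeta(H)$.
\end{theorem}

\begin{remark}
The dimension bounds are local. By Proposition \ref{p.equiv} below, \eqref{e.main} and Theorem \ref{t.allH} hold with the same proofs for the zero set in $\R^2\setminus\{0\}$ of planar fractional Brownian motion, the centered Gaussian field with covariance $\frac12(|x|^{2H}+|y|^{2H}-|x-y|^{2H})$.
\end{remark}

\begin{remark}
The coefficient $2/\Lambda$ drops below the value $1/2$ predicted by \eqref{e.kh} only when $1-H<e^{-4}\approx0.018$. This may be why simulations agree with the conjecture.
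\end{remark}

\begin{remark}
We do not compute $H_0$, so we do not decide \eqref{e.kh} at a given exponent such as $H=1/2$. Nor do we prove that all loops have exactly the same dimension.
\end{remark}

\subsection{Proof strategy}\label{ss.strategy}

We work with a planar field in which the scales are independent. Fix a smooth radial function $k\geq0$ on $\R^2$, supported in $B(0,1)$, with $\int(\partial_1k)^2=1$. Let $W$ be a white noise on $\R^2\times[0,\infty)$ and $\xi$ an independent standard normal. For $0\leq a\leq b\leq\infty$, set
\[
h_{a,b}(x)=\int_{\R^2\times[a,b)}e^{\eps u}\,k\big(e^u(x-y)\big)\,W(dy,du)\, ,\qquad F_t=\xi+h_{0,t}\, ,\qquad F=F_\infty\, .
\]

\begin{proposition}\label{p.equiv}
Let $H\in(0,1)$. Each point of $\man$ is the center of a chart $\psi:B(0,3)\to\man$ such that, for some smooth function $w>0$, the laws of $w\cdot(f^s\circ\psi)$ and $F$ on $C(\overline B(0,2))$ are equivalent. The same is true for planar fractional Brownian motion around each point of $\R^2\setminus\{0\}$.
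\end{proposition}

The main object of the proof is the rescaled gradient
\[
V_t(x)=e^{-\eps t}\,\nabla F_t(x)\, .
\]
For fixed $x$ it is a planar Ornstein--Uhlenbeck process, $dV_t=dB_t-\eps V_t\,dt$, of typical size $\eps^{-1/2}$. For $|y|\leq1$ we have
\[
e^{Ht}\big(F(x+e^{-t}y)-F(x)\big)=V_t(x)\cdot y+\text{a term of order one}.
\]
Suppose that $F(x)=0$. As long as $|V_t(x)|$ is large, $F$ is positive on one side of $x$ and negative on the other. These regions join up from one scale to the next and force a large nodal line through $x$. On the other hand, whenever $V_t(x)$ is of order one, $x$ has a chance of being encircled by a curve on which $F>0$. So $x$ belongs to a large loop, roughly speaking, when $V(x)$ avoids a disc of radius of order one. The probability of doing so up to time $T$ is $\exp(-(2+o(1))\eps T/\Lambda)$. Formula \eqref{e.kh} would require the larger rate $\eps/2$.

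In Section \ref{s.upper} we turn this picture into an upper bound. Let $U(r,\rho)$ be the union of the connected subsets of $\overline B(0,1)\cap\{|F|\leq\rho^H\}$ of diameter at least $r$.

\begin{theorem}\label{t.upper}
There is a function $\zeta:(0,1)\to(0,1]$ with $\liminf_{H\to1}\zeta(H)\Lambda/\eps\geq2$ such that, for each $H$, almost surely, for each $r>0$,
\[
\limsup_{\rho\to0}\frac{\ln\calN(U(r,\rho),\rho)}{\ln(1/\rho)}\leq2-H-\zeta(H)\, .
\]
\end{theorem}

For the lower bound we construct large sets of zeros that a nodal line cannot avoid.

\begin{definition}\label{d.gate}
A \textbf{$d$-gate} with center $x$ and size $b$ is a pair $(E_1,E_2)$ of non-empty compact sets of Hausdorff dimension at least $d$ with the following property. For each $(x_1,x_2)\in E_1\times E_2$ there are two paths $\Gamma^+,\Gamma^-\subset B(x,20b)$ from $x_1$ to $x_2$, whose union separates $B(x,b/10)$ from infinity, such that
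\[
\pm F(y)\geq\mathrm{dist}(y,\{x_1,x_2\})^H\qquad\text{for all }y\in\Gamma^\pm\, .
\]
A connected set \textbf{crosses} the gate if it meets both the open disc $B(x,b/10)$ and the complement of $\overline B(x,20b)$.
\end{definition}

\begin{theorem}\label{t.lower}
For each $\delta>0$ and each $H$ close enough to $1$, almost surely, each continuum in $\overline B(0,1)\cap\{F=0\}$ crosses $D(2+\delta)$-gates of arbitrarily small size.
\end{theorem}

This is proved in Section \ref{s.lower}, by growing a regular tree of zeros along which the gradient stays large.

Three of the ideas we use have classical origins. Following a derivative across scales as a martingale is Makarov's method for Bloch functions \cite{makarov}. Encircling typical zeros at many scales is the approach of \cite{kendall,mountford}. The recursion that extracts a regular tree from a random fractal comes from Chayes, Chayes and Durrett \cite{ccd}.

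\section{Proof of the main results}\label{s.proofs}

Here we deduce Theorems \ref{t.main}, \ref{t.cutoff} and \ref{t.allH} from the results of Subsection \ref{ss.strategy} and from Lemma \ref{l.cutoff}.

Choose finitely many charts as in Proposition \ref{p.equiv} such that the sets $\psi(B(0,1/2))$ cover $\man$. Almost surely, the conclusions of Theorems \ref{t.upper} and \ref{t.lower} hold in each chart for the field $G=w\cdot(f^s\circ\psi)$.\footnote{No measurability question arises. By Lusin's theorem, a property that holds almost surely for $F$ holds on a $\sigma$-compact set of functions of full measure.} By the boundary bumping theorem, each point of a continuum of diameter at least $r$ lies in a subcontinuum which, in one of the charts, is contained in $\overline B(0,1)$ and has diameter at least some $r'=r'(r)>0$.

We use gates as follows. Let $\rho\geq0$, and let $\calC$ be a connected set which crosses a gate and on which $|G|\leq\rho^H$. For each $(x_1,x_2)$, the set $\calC$ contains a point of $\Gamma^+\cup\Gamma^-$, and this point is within distance $\rho$ of $x_1$ or $x_2$. As the pair is arbitrary,
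\begin{equation}\label{e.gate}
\text{for some $i\in\{1,2\}$, each point of $E_i$ is within distance $\rho$ of a point of $\calC$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.allH}]
By Theorem \ref{t.upper}, for each $r>0$, the union of the continua in $Z$ of diameter at least $r$ has upper Minkowski dimension at most $2-H-\zeta(H)$. Take the union over $r=1/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The upper bound in \eqref{e.main} follows from the previous proof and the asymptotics of $\zeta$. The lower bound follows from Theorem \ref{t.lower} and \eqref{e.gate} with $\rho=0$. Now let $\calC$ be a component of $Z$ with more than one point.

First, $\calC$ is locally connected. Otherwise it contains a sequence of pairwise disjoint continua that converges in the Hausdorff metric to a continuum \cite[Chapter I, \S12]{whyburn}. The limit crosses a gate, so all but finitely many terms of the sequence cross it too. By \eqref{e.gate} each of these contains $E_1$ or $E_2$, which contradicts disjointness.

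Next, almost surely $Z$ contains no simple triod, that is, no homeomorphic copy of the letter Y. Indeed, a family of disjoint triods in the plane is countable \cite{moore}, so only countably many level sets of $h_{0,\infty}$ contain one. Since $\xi$ is independent of $W$, almost surely $\{F=0\}$ contains none, and Proposition \ref{p.equiv} applies. A locally connected continuum without simple triods is an arc or a Jordan curve \cite[8.40]{nadler}.

Suppose that $\calC$ is an arc. We work in a neighborhood of $\calC$ homeomorphic to a disc. Take a small gate crossed by $\calC$ and a pair of paths $\Gamma^\pm$ as in Definition \ref{d.gate}. They have a common endpoint in $\calC$. Pick $y^\pm\in\Gamma^\pm\setminus Z$. By Zoretti's theorem \cite[Chapter VI, \S3]{whyburn}, $\calC$ is enclosed by Jordan curves that avoid $Z$ and lie arbitrarily close to $\calC$. An arc does not separate the plane, so we may choose such a curve with $y^+$ and $y^-$ outside it. This curve meets $\Gamma^+$, where $f^s\geq0$, and $\Gamma^-$, where $f^s\leq0$. Hence it meets $Z$, a contradiction.
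\end{proof}

\begin{proof}[Proof of Theorem \ref{t.cutoff}]
Take $H$ so close to $1$ that $2-H-\zeta(H)\leq D(2-\delta/2)$ and that Theorem \ref{t.lower} holds with $\delta/2$. Fix a small $\eta>0$ and set $\rho_L=L^{-1/2+\eta}$. By Lemma \ref{l.cutoff}, for large $L$, in each chart we have $|G|\leq\rho_L^H$ on the zero set of $f^s_L$.

By Theorem \ref{t.upper}, the nodal components of diameter at least $r$ are covered by $\rho_L^{-D(2-\delta/2)+o(1)}$ discs of radius $\rho_L$. Each of these is covered by $O(L^{2\eta})$ discs of radius $L^{-1/2}$. For small $\eta$ this gives the upper bound.

Suppose that one of the lower bounds fails for components $\calC_L$ along a sequence $L\to\infty$. After extraction, $\calC_L$ converges to a continuum in $Z$, which crosses a $D(2+\delta/2)$-gate. Then $\calC_L$ crosses it too for large $L$. The lower Minkowski dimension of $E_1$ and $E_2$ is at least their Hausdorff dimension, so \eqref{e.gate} gives
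\[
\calN\big(\calC_L,L^{-1/2}\big)\geq\calN(\calC_L,\rho_L)\geq\rho_L^{-D(2+\delta/2)+o(1)}\, .
\]
For small $\eta$, this exceeds $L^{D(2+\delta)/2}$ by a positive power of $L$. Since $\calC_L$ is connected, its length is at least a constant times $L^{-1/2}\calN(\calC_L,L^{-1/2})$. So both lower bounds hold for large $L$, a contradiction.
\end{proof}

\section{Tools for fractional Gaussian fields}\label{s.tools}

This section collects the estimates used in the rest of the paper. From Subsection \ref{ss.point} on, unless stated otherwise, the constants $c,C>0$ depend only on $k$ and on a positive lower bound for $H$. In particular they are uniform as $H\to1$.

\subsection{Comparison with the planar field}

\begin{proof}[Proof of Proposition \ref{p.equiv}]
The covariance operator $A_F$ of $F$ is the sum of the operator with kernel $1$ and of the Fourier multiplier
\[
\int_0^\infty e^{-2su}\,|\hat k(e^{-u}\nu)|^2\,du=|\nu|^{-2s}\int_0^{|\nu|}r^{2s-1}|\hat k(r)|^2\,dr\, .
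\]
This symbol is smooth and positive. At infinity it equals $a_H^2|\nu|^{-2s}$, for some $a_H>0$, up to a rapidly decreasing term.

Take isothermal coordinates, $g=e^{2\varphi}|dx|^2$, and set $w=a_He^{-H\varphi}$ and $G=wf^s$. With respect to Lebesgue measure, the covariance operator of $G$ is $A_G=w\Delta^{-s}e^{-2\varphi}w$, where $\Delta^{-s}$ vanishes on constants. By Seeley's theorem \cite{seeley}, $A_G$ is a classical pseudodifferential operator with principal symbol $a_H^2|\nu|^{-2s}$. Let $a_1(x,\nu)$ be the term of degree $-2s-1$ in its symbol. In Seeley's construction the term of degree $-2s-j$ has the parity of $j$ in $\nu$, and composition with multiplication operators preserves this. So $a_1$ is odd. On the other hand, $A_G$ is symmetric and its principal symbol does not depend on $x$, so $a_1$ is real. As the kernel of $A_G$ is real, $a_1(x,-\nu)=\overline{a_1(x,\nu)}$. Hence $a_1=0$, and $A_G-A_F$ has order $-2s-2$.

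Let $\mathcal E$ be the closure of $C_c^\infty(B(0,2))$ in the Sobolev space $H^{-s}(\R^2)$, equipped with the equivalent norm $\langle A_Fu,u\rangle^{1/2}$. On $\mathcal E$, the form $\langle A_Gu,u'\rangle$ is represented by $\mathrm{Id}+S$, where $\|Su\|_{\mathcal E}\leq C\|u\|_{H^{-s-2}}$. The inclusion $\mathcal E\to H^{-s-2}$ is Hilbert--Schmidt, because $\sum_{\nu\in\Z^2}(1+|\nu|^2)^{-2}<\infty$. So $S$ is Hilbert--Schmidt. If $u\in\mathcal E$ and $\langle A_Gu,u\rangle=0$, then the distribution $wu$ annihilates all non-constant eigenfunctions. It is therefore a multiple of the area measure, and its support forces $u=0$. Thus $\mathrm{Id}+S$ is invertible, and the Feldman--H\'ajek theorem (see \cite{bogachev}) gives the equivalence.

For fractional Brownian motion, take an affine conformal chart avoiding the origin, and a constant $w$. There the covariance is $-\frac12|x-y|^{2H}$ up to a smooth kernel, so $A_G-A_F$ is smoothing for the right choice of $w$. The variance of the field tested against $u$ is a multiple of $\int|\hat u(\nu)-\hat u(0)|^2|\nu|^{-2s}d\nu$, which vanishes only when $u$ is supported at the origin. We conclude as before.
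\end{proof}

\begin{lemma}\label{l.cutoff}
For each $\eta>0$, almost surely, $\|f^s-f^s_L\|_\infty=O(L^{-H/2+\eta})$.
\end{lemma}

\begin{proof}
The local Weyl law gives $\sum_{\lambda_j\leq L}e_j(x)^2=O(L)$ uniformly in $x$. Hence, for $0<\alpha<H$, the variance of $\Delta^{\alpha/2}(f^s-f^s_L)(x)$ is $O(L^{\alpha-H})$. For $p>2/\alpha$, the Sobolev inequality yields $\E\|f^s-f^s_L\|_\infty^p=O(L^{(\alpha-H)p/2})$. Take $\alpha<\eta$ and $p$ large, and apply the Borel--Cantelli lemma along $L=\lambda_j\asymp j$.
\end{proof}

\subsection{The field seen from a point}\label{ss.point}

Let $\calF_t$ be generated by $\xi$ and the noise in $\R^2\times[0,t)$. The following properties come directly from the definition.
\begin{itemize}
\item The family $\big(e^{Ht}h_{t+a,t+b}(x+e^{-t}\,\cdot\,)\big)_{a,b}$ is independent of $\calF_t$ and has the law of $(h_{a,b})_{a,b}$.
\item On a set $A$, the fields $h_{t,b}$ depend only on the noise at points $(y,u)$ with $u\geq t$ and $\mathrm{dist}(y,A)\leq e^{-u}$.
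\item For fixed $x$, $dV_t(x)=dB_t-\eps V_t(x)\,dt$, where $B$ is a standard planar Brownian motion. Since $\int k\nabla k=0$, this process is independent of $(h_{a,b}(x))_{a,b}$.
\end{itemize}
By scaling and a union bound, for $|\alpha|\leq2$ and $j\in\N$,
\begin{equation}\label{e.sup}
\E\sup_{B(0,20)}|\partial^\alpha h_{j,j+1}|\leq Ce^{(|\alpha|-H)j}\sqrt{1+j}\, .
\end{equation}
So $F_t\to F$ locally uniformly along the integers, and $F$ is locally H\"older of every order less than $H$. For $t\in\N$, we measure the distance from $F$ to an affine function by
\[
Q_t(x,a)=\sup_{B(x,ae^{-t})}\Big(e^{(H-2)t}\,|\nabla^2h_{0,t}|+e^{Ht}\,|h_{t,\infty}|\Big)\, .
\]

By stationarity we now take $x=0$ and write $V_t=V_t(0)$. We sort the noise according to the scale at which it is seen from the origin. Set $\sigma(y,u)=\min(u,\ln_+(1/|y|))$, and let $\calG_t$ be generated by the noise in $\{\sigma<t\}$. We have $\sigma=u$ on the cone $|y|\leq e^{-u}$, so $V$ is an Ornstein--Uhlenbeck process for the filtration $(\calG_t)$ as well.

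For $j\in\N$, write the contribution of $\{j\leq\sigma<j+1\}$ to $h_{0,\infty}$ as $e^{-Hj}G_j(e^j\,\cdot\,)$, and let $G_{j,i}$ be the part of $G_j$ coming from $u<j+i$. The $G_j$ are independent. For $j\geq1$ they have the same law, are supported in $B(0,2)$, and satisfy $\mathrm{Var}\,G_j(0)\geq c$. If $j\leq\sigma<j+1\leq u$ then $e^j|y|>1/e$, so $G_j=G_{j,i}$ on $B(0,1/4)$ for all $i\geq4$. Set
\[
\omega_j=\|G_j\|_{C^0(B(0,20))}+\sum_{i=1}^4\|G_{j,i}\|_{C^2(B(0,20))}\, .
\]
The fields $G_j$ and $G_{j,i}$ are conditional expectations of copies of $h_{0,\infty}$ and $h_{0,i}$. So $\E\,\omega_j\leq C$ by \eqref{e.sup}, and the $\omega_j$ have uniformly Gaussian tails by the Borell--TIS inequality. By independence and Jensen's inequality,
\begin{equation}\label{e.exp}
\E\exp\Big(\sum_ja_j\omega_j\Big)\leq\exp\Big(C(a)\sum_ja_j\Big)\qquad\text{whenever }0\leq a_j\leq a\text{ for all }j\, .
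\end{equation}

Finally, for $t\in\N$ and $\theta\in S^1$, define
\begin{align*}
X_t(\theta)&=e^{Ht}\big(F(e^{-t}\theta)-F(0)\big)\, ,\\
X_{t,j}(\theta)&=e^{H(t-j)}\big(G_j(e^{j-t}\theta)-G_j(0)\big)\, ,\\
Y_{t,j}(\theta)&=X_{t,j}(\theta)-\mathbf 1_{j<t}\,e^{-\eps(t-j)}\nabla G_j(0)\cdot\theta\, .
\end{align*}

\begin{lemma}\label{l.point}
For each $t\in\N$,
\[
V_t=\sum_{j<t}e^{-\eps(t-j)}\nabla G_j(0)\, ,\qquad X_t(\theta)=\sum_jX_{t,j}(\theta)=V_t\cdot\theta+\sum_jY_{t,j}(\theta)\, ,
\]
\[
\|Y_{t,j}\|_\infty\leq Ce^{-H|t-j|}\omega_j\, ,\qquad Q_t(0,20)\leq C\sum_je^{-H|t-j|}\omega_j\, .
\]
Moreover, $X_{t,t+1}=Y_{t,t+1}$ is the constant function $-e^{-H}G_{t+1}(0)$.
\end{lemma}

\begin{proof}
The first identity holds because $\sigma=u$ on the cone $|y|\leq e^{-u}$, and the formulas for $X_t$ follow. For $j\leq t-2$, Taylor's formula on $B(0,1/4)$ gives $\|Y_{t,j}\|_\infty\leq Ce^{(H-2)(t-j)}\omega_j$, and $2-H\geq H$. For $j\geq t-1$ the bound is immediate.

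For $Q_t$, consider the disc $B(0,20e^{-t})$ and note that $20e^{-5}<1/4$. On this disc, the pieces with $j\leq t-5$ contribute only to $h_{0,t}$, with Hessian at most $Ce^{(2-H)j}\omega_j$. Those with $j\geq t$ contribute only to $h_{t,\infty}$, and are bounded by $e^{-Hj}\omega_j$. Each of the remaining pieces splits into $G_{j,t-j}$ and $G_j-G_{j,t-j}$, both controlled by $\omega_j$.

The last statement holds because $G_{t+1}$ vanishes on the circle of radius $e>2$.
\end{proof}

By Lemma \ref{l.point}, \eqref{e.exp} and Markov's inequality, for each $x$ and each finite set $S\subset\N$,
\begin{equation}\label{e.many}
\prob\big[\forall t\in S,\ Q_t(x,20)+\eps|V_t(x)|>\Lambda\big]\leq e^{(C-\Lambda)|S|}\, .
\end{equation}
We also need a tail bound when the value at $x$ is pinned.

\begin{lemma}\label{l.pinned}
For all $t\in\N$, $\ell\geq1$, $a>0$ and each interval $I$,
\[
\prob\big[h_{0,\ell}(x)\in I,\ Q_t(x,5)>a\big]\leq C|I|e^{-ca^2}\, .
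\]
\end{lemma}

\begin{proof}
We have $Q_t(x,5)=\|\Phi\|$ for a centered Gaussian vector $\Phi$ with $\E\|\Phi\|\leq C$. The variable $\chi=h_{0,\ell}(x)$ has variance in $[c,C]$. Write $\Phi=\Phi'+\chi\phi$, with $\Phi'$ independent of $\chi$ and $\phi$ deterministic. By Jensen's inequality, $\E\|\Phi'\|\leq C$ and $\|\phi\|\leq C$. If $\|\Phi\|>a$, then $\|\Phi'\|>a/2$ or $|\chi|>ca$. In the first case use independence and the Borell--TIS inequality. In the second case use the density of $\chi$.
\end{proof}

\subsection{Two estimates for the Ornstein--Uhlenbeck process}

Let $\prob_v$ be the law of the solution of $dV_t=dB_t-\eps V_t\,dt$ started at $v\in\R^2$. In this subsection and in Section \ref{s.lower}, $o(1)$ refers to the limit $\eps\to0$.

\begin{lemma}\label{l.hit}
Let $\delta\in(0,1)$, $\mu=(2-\delta)\eps/\Lambda$ and $\tau=\inf\{t:|V_t|\leq1\}$. If $\Lambda\geq8/\delta$, then
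\[
\E_v\big[e^{\mu\tau}\big]\leq1+\frac{8\ln_+|v|}{\delta\Lambda}+\eps|v|^2\, .
\]
\end{lemma}

\begin{proof}
Set $b=\delta/8$, $z=\eps|v|^2$ and $u(v)=b\Lambda+\ln|v|+bz$ for $|v|\geq1$. The generator $\mathcal A=\frac12(\partial_1^2+\partial_2^2)-\eps v\cdot\nabla$ satisfies $\mathcal A\ln|v|=-\eps$ and $\mathcal Az=2\eps(1-z)$. Since $\ln|v|\leq(\Lambda+z)/2$,
\[
\frac{\mathcal Au+\mu u}{\eps}\leq-1+2b(1-z)+(2-\delta)\Big(b+\frac12\Big)+\frac{2z}{\Lambda}\leq2z\Big(\frac1\Lambda-b\Big)\leq0\, .
\]
So $e^{\mu(t\wedge\tau)}u(V_{t\wedge\tau})$ is a supermartingale. As $u\geq b\Lambda$, we get $\E_v[e^{\mu\tau}]\leq u(v)/(b\Lambda)$.
\end{proof}

From now on we set
\begin{equation}\label{e.param}
K=\Lambda^3\, ,\qquad R=\eps^{-1/2}/\Lambda\, ,\qquad\ell_0=\lceil\Lambda^3\rceil\, ,\qquad\ell=\lceil\Lambda^3/\eps\rceil\, ,\qquad\ell'=\ell-\ell_0\, .
\end{equation}

\begin{lemma}\label{l.avoid}
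There exists $p=p(\eps)=\exp(-(2+o(1))\Lambda^2)$ such that, for $R/2\leq|v|\leq2\eps^{-2}$,
\[
\prob_v\big[\,|V_t|\geq K\text{ for all }t\leq\ell',\ \ R\leq|V_{\ell'}|\leq\eps^{-2}\,\big]\geq p\, .
\]
\end{lemma}

\begin{proof}
The vector $V_t$ is Gaussian with mean $e^{-\eps t}v$ and covariance $\varsigma_t^2\,\mathrm{Id}$, where $\varsigma_t^2=(1-e^{-2\eps t})/(2\eps)$ satisfies $1/t\leq\varsigma_t^{-2}\leq2\eps+1/t$. Cut $[0,\ell']$ into $\lceil\Lambda^{5/2}\rceil$ intervals of equal length $a\sim\sqrt\Lambda/\eps$. We bound the probability of hitting the disc $\overline B(0,K)$ during one interval by comparing occupation times.

Start from $|v|\geq R/2$. For $t\leq R^2/\Lambda^2$ we have $\prob_v[|V_t|\leq K]\leq e^{-c\Lambda^2}$. For all $t$ this probability is at most $K^2(\eps+1/(2t))$. So the expected time spent in the disc before time $a+1/\eps$ is at most
\[
K^2\big(\eps a+O(\ln\Lambda)\big)=(1+o(1))K^2\sqrt\Lambda\, .
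\]
Start instead from a point of the disc. For $K^2\Lambda\leq t\leq1/\eps$, the density of $V_t$ on the disc is at least $(1-o(1))/(2\pi t)$. So the expected time spent in the disc before time $1/\eps$ is at least $(1-o(1))K^2\Lambda/2$.

By the strong Markov property, the process started from $|v|\geq R/2$ hits the disc before time $a$ with probability at most $(2+o(1))\Lambda^{-1/2}$. Also, $\prob_v[|V_a|<R]\leq R^2/(2\varsigma_a^2)=O(\Lambda^{-2})$. Apply these bounds on each interval in turn. With probability at least
\[
\big(1-(2+o(1))\Lambda^{-1/2}\big)^{\lceil\Lambda^{5/2}\rceil}=\exp\big(-(2+o(1))\Lambda^2\big)\, ,
\]
the disc is avoided up to time $\ell'$ and $|V_{\ell'}|\geq R$. Finally, $\prob_v[|V_{\ell'}|>\eps^{-2}]\leq e^{-c/\eps}$, which is negligible in comparison.
\end{proof}

\section{The upper bound}\label{s.upper}

In this section we prove Theorem \ref{t.upper}. We call $t\in\N$ a \textbf{wall} for $x$ if $F\geq F(x)+e^{-Ht}$ on the circle $\partial B(x,e^{-t})$. For $x=0$ this means that $X_t\geq1$ on $S^1$. Let $\pi(t_0,T)$ be the probability that a given point has no wall in $[t_0,T]$, and set
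\[
\zeta(H)=1\wedge\inf_{t_0\geq1}\ \liminf_{T\to\infty}\ \frac{-\ln\pi(t_0,T)}{T}\, .
\]

\subsection{The probability of having no wall}

\begin{lemma}\label{l.wall1}
For each $H\in(0,1)$, $\zeta(H)>0$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $H$. Let $\gamma=\min(H,\eps)$. By Lemma \ref{l.point}, $\|X_{t,j}\|_\infty\leq Ce^{-\gamma|t-j|}\omega_j$. Fix an integer $m\geq2$ and let $n$ be the number of multiples of $2m$ in $[t_0,T]$. At these times the sums $\sum_{|j-t|<m}X_{t,j}$ are independent. Each is at least $2$ on all of $S^1$ with probability at least some $\kappa>0$ that does not depend on $m$. Indeed, $X_{t,t+1}$ is a non-degenerate Gaussian constant, independent of the other terms, and the sum of the other terms has bounded expected norm.

By \eqref{e.exp}, the probability that the remainder $\sum_{|j-t|\geq m}\|X_{t,j}\|_\infty$ exceeds $1$ at all times of a given set $S$ is at most $\exp((C-e^{\gamma m})|S|)$. So, for $m$ large,
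\[
\pi(t_0,T)\leq\prob\big[\mathrm{Bin}(n,\kappa)<\kappa n/2\big]+2^n\exp\big((C-e^{\gamma m})\kappa n/2\big)\leq2e^{-cn}\, .\qedhere
\]
\end{proof}

\begin{lemma}\label{l.wall2}
We have $\liminf_{H\to1}\zeta(H)\Lambda/\eps\geq2$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$, let $\mu$ be as in Lemma \ref{l.hit}, and assume that $\eps$ is small in terms of $\delta$. Set $m=\lceil10\ln\Lambda\rceil$ and $n=\lceil\eps T/\Lambda^2\rceil$. Call an integer $t$ a \emph{success} if
\[
V_t\cdot\theta+\sum_{|j-t|<m}Y_{t,j}(\theta)\geq2\qquad\text{for all }\theta\in S^1\, ,
\]
and call it \emph{spoiled} if $\sum_{|j-t|\geq m}\|Y_{t,j}\|_\infty>1$. By Lemma \ref{l.point}, a success that is not spoiled is a wall.

\medskip\noindent\textbf{Few times are spoiled.} We have $e^{-Hm}\leq\Lambda^{-5}$. By \eqref{e.exp}, all times in a given set $S$ are spoiled with probability at most $e^{(C-\Lambda^5)|S|}$. Hence
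\begin{equation}\label{e.spoiled}
\prob\big[\text{at least $n$ times in $[1,T]$ are spoiled}\big]\leq(eT/n)^n\,e^{(C-\Lambda^5)n}\leq e^{-\eps T}\, .
\end{equation}

\medskip\noindent\textbf{Many times are successes.} Let $\tau_1$ be the first time after $t_0$ at which $|V|\leq1$. Given $\tau_i$, set $t_i=\lceil\tau_i\rceil+m$, and let $\tau_{i+1}$ be the first time after $t_i+m$ at which $|V|\leq1$. Let $I_i$ be the indicator that $t_i$ is a success. It is $\calG_{\tau_{i+1}}$-measurable.

Condition on $\calG_{\tau_i}$ and write $t=t_i$. The event $|V_t|\leq1$ has probability at least $c/m$. The sum of the $\|Y_{t,j}\|_\infty$ over $|j-t|<m$, $j\neq t+1$, exceeds $m^{1/4}$ with probability at most $Ce^{-m^{1/4}}$, by \eqref{e.exp}. Independently of these two events, $Y_{t,t+1}\geq m^{1/4}+3$ with probability at least $e^{-C\sqrt m}$. Therefore
\[
\prob[I_i=1\,|\,\calG_{\tau_i}]\geq\big(c/m-Ce^{-m^{1/4}}\big)e^{-C\sqrt m}\geq\Lambda^{-1/2}\, .
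\]
Next, $\E[|V_{t+m}|^2\,|\,\calG_{\tau_i}]\leq Cm$, so Lemma \ref{l.hit} gives
\[
\E\big[e^{\mu(\tau_{i+1}-\tau_i)}\,\big|\,\calG_{\tau_i}\big]\leq e^{\mu(2m+1)}\Big(1+\frac{Cm}{\delta\Lambda}\Big)\leq1+\tfrac12\Lambda^{-1/2}\, .
\]
For $y\geq1$ we have $y2^{-I_i}\leq y-I_i/2$. So the last two bounds show that $e^{\mu\tau_i}2^{-(I_1+\dots+I_{i-1})}$ is a supermartingale. Stop it at the first index $J$ with $\tau_J>T-m-1$. All the times $t_i$ with $i<J$ lie in $[t_0,T]$, so
\begin{equation}\label{e.success}
\prob\big[\text{fewer than $n$ successes in }[t_0,T]\big]\leq2^ne^{-\mu(T-m-1)}\,\E\big[e^{\mu\tau_1}\big]\, .
\end{equation}
The last expectation is finite by Lemma \ref{l.hit}.

If there is no wall in $[t_0,T]$, one of the events in \eqref{e.spoiled} and \eqref{e.success} occurs. So $\zeta(H)\geq\mu-\eps/\Lambda^2$ for all small $\eps$, and $\delta$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{t.upper}}

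\begin{proof}[Proof of Theorem \ref{t.upper}]
The properties of $\zeta$ are given by Lemmas \ref{l.wall1} and \ref{l.wall2}. Fix $r>0$, a small $\eta>0$, and $t_0\geq1$ with $2e^{-t_0}<r$. For $T\in\N$, let $M_T$ be the number of points $x\in e^{-T}\Z^2\cap B(0,2)$ that satisfy $|F(x)|\leq e^{-(1-\eta)HT}$ and have no wall in $[t_0,(1-2\eta)T]$. Walls do not depend on $\xi$, which has a bounded density, so
\[
\E[M_T]\leq Ce^{2T}\,e^{-(1-\eta)HT}\,\pi\big(t_0,(1-2\eta)T\big)\, .
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely $M_T\leq e^{(2-H-\zeta+4\eta)T}$ for all large $T$.

Let $e^{-T-1}<\rho\leq e^{-T}$, and let $\calC$ be one of the connected sets that make up $U(r,\rho)$. Let $x\in e^{-T}\Z^2$ be within distance $e^{-T}$ of a point of $\calC$. For large $T$, H\"older continuity gives $|F(x)|\leq e^{-(1-\eta)HT}$. If $x$ had a wall $t\in[t_0,(1-2\eta)T]$, we would have $F>\rho^H$ on $\partial B(x,e^{-t})$. Then $\calC$ would lie inside this circle and have diameter less than $r$. So $x$ is counted by $M_T$, and $\calN(U(r,\rho),\rho)\leq CM_T$. To conclude, let $\eta$ and $r$ tend to $0$ along sequences.
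\end{proof}

\section{The lower bound}\label{s.lower}

In this section we prove Theorem \ref{t.lower}. We use the parameters \eqref{e.param} and assume throughout that $\eps$ is small. The proof has three steps.
\begin{itemize}
\item Near an approximate zero with a large gradient, we find many such points $\ell$ scales further down. Iterating gives a Cantor set of zeros.
\item Two such Cantor sets, on either side of a point, form a gate.
\item The zeros that are not surrounded by a gate are too few to contain a continuum.
\end{itemize}

\subsection{A tree of zeros}\label{ss.tree}

A pair $(z,t)\in\R^2\times\N$ is a \textbf{seed} if
\[
e^{Ht}|F_t(z)|\leq\Lambda^2\, ,\qquad R\leq|V_t(z)|\leq\eps^{-2}\, ,\qquad e^{(H-2)t}\sup_{B(z,5e^{-t})}|\nabla^2F_t|\leq\Lambda^2\, .
\]
Given a seed, we condition on $\calF_t$ and rescale so that $(z,t)=(0,0)$. The field then takes the form $F_t=F_0+h_{0,t}$, where $F_0$ is now a deterministic function satisfying the three bounds above. We still write $V_t=e^{-\eps t}\nabla F_t$. The following definitions are made in these coordinates, and all estimates are uniform in $F_0$.

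Let $\calL=20e^{-\ell}\Z^2\cap B(0,1)$. A point $z\in\calL$ is a \textbf{candidate} if
\[
|F_\ell(z)|\leq e^{-H\ell}\, ,\qquad|V_t(z)|\geq K\text{ for }t=0,\dots,\ell\, ,\qquad R\leq|V_\ell(z)|\leq\eps^{-2}\, .
\]
It is a \textbf{child} if in addition $(z,\ell)$ is a seed. A point $z\in\calL$ is \textbf{rough} if $Q_t(z,5)>\Lambda^2/2$ for some $t\in\{0,\dots,\ell\}$. A candidate that is not rough is a child, because $F_0$ contributes at most $e^{-\ell}\Lambda^2$ to the rescaled Hessian at time $\ell$. With $p$ as in Lemma \ref{l.avoid}, set
\begin{equation}\label{e.N}
N=\big\lceil\eps^5p\,e^{(2-H)\ell}\big\rceil\, ,\qquad\text{so that}\qquad\frac{\ln N}{\ell}=2-H-(2+o(1))\frac{\eps}{\Lambda}\, .
\end{equation}

\begin{lemma}\label{l.children}
With probability $1-o(1)$, a seed has at least $4N$ children, and at most $N$ of its children are rough.
\end{lemma}

\begin{proof}
By Lemma \ref{l.pinned}, the expected number of rough candidates is at most
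\[
Ce^{2\ell}\cdot e^{-H\ell}\,(\ell+1)\,e^{-c\Lambda^4}=o(N)\, .
\]
So it is enough to find $5N$ candidates with probability $1-o(1)$.

\medskip\noindent\textbf{The first $\ell_0$ scales.} By \eqref{e.sup} and Markov's inequality, with probability $1-o(1)$ we have $|h_{0,t}|+|\nabla h_{0,t}|\leq\Lambda^6$ on $B(0,1)$ for $t=0,\dots,\ell_0$. Condition on $\calF_{\ell_0}$ and assume that this holds. Let $v=\nabla F_0(0)$. Since $\Lambda^6=o(R)$ and $\eps\ell_0=o(1)$, for these $t$ and all $x\in B(0,1)$,
\[
R/2\leq|V_t(x)|\leq2\eps^{-2}\, ,\qquad|F_{\ell_0}(x)-v\cdot x|\leq3\Lambda^6\, .
\]
So $F_{\ell_0}$ vanishes somewhere on each unit segment parallel to $v$ with midpoint in $v^\perp\cap B(0,1/2)$. This gives $ce^{\ell_0}$ zeros at mutual distance at least $e^{-\ell_0}$. On the disc of radius $\eps^2e^{-\ell_0}/2$ around each of them, $|F_{\ell_0}|\leq e^{-H\ell_0}$. Hence the set $\calL'=\{z\in\calL:|F_{\ell_0}(z)|\leq e^{-H\ell_0}\}$ has cardinality
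\[
M\geq c\,\eps^4e^{2\ell-\ell_0}\, .
\]
Let $\Sigma$ be the number of candidates in $\calL'$. The moments below are conditional on $\calF_{\ell_0}$.

\medskip\noindent\textbf{The mean of $\Sigma$.} For $z\in\calL'$, the variable $h_{\ell_0,\ell}(z)$ has standard deviation comparable to $e^{-H\ell_0}$ and is independent of the process $V(z)$. By Lemma \ref{l.avoid}, $z$ is a candidate with probability at least $cp\,e^{-H\ell'}$. So
\[
\E[\Sigma]\geq cMp\,e^{-H\ell'}\geq c\,\eps^4p\,e^{(2-H)\ell-\eps\ell_0}\geq10N\, .
\]

\medskip\noindent\textbf{The variance of $\Sigma$.} Two points at distance greater than $2e^{-\ell_0}$ are candidates independently. Let $z,z'$ be at distance $d\in[20e^{-\ell},2e^{-\ell_0}]$. The sum and the difference of $h_{\ell_0,\ell}(z)$ and $h_{\ell_0,\ell}(z')$ are independent. The sum has variance at least $ce^{-2H\ell_0}$, because $k\geq0$. The difference has variance at least $cd^{2H}$, because the scales $u\geq\ln(2/d)$ contribute independently at the two points. So both points are candidates with probability at most $Ce^{-H\ell'}(e^\ell d)^{-H}$. A single point is a candidate with probability at most $Ce^{-H\ell'}$. Summing over pairs gives $\mathrm{Var}\,\Sigma\leq CMe^{-H\ell'}e^{(2-H)\ell'}$, and therefore
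\[
\frac{\mathrm{Var}\,\Sigma}{\E[\Sigma]^2}\leq\frac{Ce^{2\ell'}}{Mp^2}\leq\frac{Ce^{-\ell_0}}{\eps^4p^2}=o(1)\, .
\]
By Chebyshev's inequality, $\Sigma\geq5N$ with probability $1-o(1)$.
\end{proof}

Declare every seed to be $0$-fertile. Say that a seed is $(i+1)$-fertile if at least $N$ of its children are $i$-fertile and not rough. These conditions become stronger as $i$ grows. A seed is \textbf{fertile} if it is $i$-fertile for all $i$. Since it has finitely many children, a fertile seed has $N$ children that are fertile and not rough. By induction on $i$, these properties of a seed $(z,t)$ depend only on
\begin{equation}\label{e.local}
\text{the field $F_t$ on $B(z,5e^{-t})$ and the noise in }B(z,7e^{-t})\times[t,\infty)\, .
\end{equation}

\begin{lemma}\label{l.fertile}
There exists $q=o(1)$ such that, given $\calF_t$, a seed $(z,t)$ is fertile with probability at least $1-q$.
\end{lemma}

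\begin{proof}
Let $q_i$ be the supremum over $F_0$ of the probability of not being $i$-fertile. Let $\eta=o(1)$ bound the failure probability in Lemma \ref{l.children}. The children are $\calF_\ell$-measurable. If there are at least $4N$ of them, select $4N$ by a fixed rule. By \eqref{e.local} and the spacing of $\calL$, given $\calF_\ell$ they are $i$-fertile independently. If $2N$ of them are $i$-fertile and at most $N$ children are rough, then the seed is $(i+1)$-fertile. Hence
\[
q_{i+1}\leq\eta+2^{4N}q_i^{2N}=\eta+(4q_i)^{2N}\, .
\]
Since $q_0=0$, this gives $q_i\leq2\eta$ for all $i$ as soon as $\eta\leq1/64$.
\end{proof}

\subsection{From fertile seeds to gates}

\begin{lemma}\label{l.cantor}
Let $(z,t)$ be a fertile seed. There is a compact set $E\subset\overline B(z,2e^{-t})$ of zeros of $F$, with $\dimh E\geq(\ln N)/\ell$, such that the following holds for each $x\in E$ and each sign. The disc $\overline B(x,e^{-t})$ contains a disc of diameter $0.9\,e^{-t}$, each point of which is joined to $x$ by a path in $\overline B(x,e^{-t})$ along which $\pm F(y)\geq|y-x|^H$.
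\end{lemma}

\begin{proof}
Rescale so that $(z,t)=(0,0)$. Choose $N$ fertile children that are not rough, and repeat this with each of them. To each point $z_i$ of generation $i$ attach the disc $\overline B(z_i,2e^{-i\ell})$. These discs are nested along branches, and those of generation $i$ are at mutual distance at least $16e^{-i\ell}$. Let $E$ be the resulting Cantor set. Giving mass $N^{-i}$ to each disc of generation $i$, the mass distribution principle yields $\dimh E\geq(\ln N)/\ell$. If $x=\lim z_i\in E$, then $F(x)=\lim F_{i\ell}(z_i)=0$.

Let $j\in\N$ and choose $i$ with $i\ell\leq j\leq(i+1)\ell$. Then $\overline B(x,e^{-j})\subset\overline B(z_{i+1},3e^{-j})\subset B(z_i,5e^{-i\ell})$. Since $(z_i,i\ell)$ is a seed and its child $z_{i+1}$ is not rough, on the middle disc we have
\[
e^{(H-2)j}|\nabla^2F_j|\leq2\Lambda^2\qquad\text{and}\qquad e^{Hj}|F-F_j|\leq\Lambda^2\, .
\]
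Set $v_j=V_j(z_{i+1})$, so that $|v_j|\geq\Lambda^3$. By Taylor's formula and $F(x)=0$,
\[
\big|e^{Hj}F(x+e^{-j}y)-v_j\cdot y\big|\leq C\Lambda^2\qquad\text{for }|y|\leq1\, .
\]
It follows that $\pm F\geq e^{-Hj}$ on the convex cap
\[
P_j^\pm=\big\{x+e^{-j}y\ :\ |y|\leq1,\ \pm v_j\cdot y\geq|v_j|/20\big\}\, .
\]
The set $P_j^\pm\cap\overline B(x,e^{-j-1})$ contains a disc of diameter $0.8\,e^{-j-1}$, so it does not fit in the strip between $P_{j+1}^+$ and $P_{j+1}^-$. It cannot meet $P_{j+1}^\mp$, because of the sign of $F$. So it meets $P_{j+1}^\pm$. Starting from any point of $P_0^\pm$, we can therefore follow one segment in each of $P_0^\pm,P_1^\pm,\dots$, and this path converges to $x$. Finally, $P_0^\pm$ contains a disc of diameter $0.9$.
\end{proof}

When $V_t(x)\neq0$, let $w_1(x,t)$ and $w_2(x,t)$ be the two points at distance $10e^{-t}$ from $x$ in the directions orthogonal to $V_t(x)$.

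\begin{lemma}\label{l.gate}
Suppose that
\[
|F(x)|\leq e^{-Ht}\, ,\qquad|V_t(x)|\geq2R\, ,\qquad Q_t(x,20)+\eps|V_t(x)|\leq\Lambda\, .
\]
Then $(w_1(x,t),t)$ and $(w_2(x,t),t)$ are seeds. If both are fertile, there is a $\frac{\ln N}{\ell}$-gate with center $x$ and size $e^{-t}$.
\end{lemma}

\begin{proof}
Rescale so that $(x,t)=(0,0)$, and choose axes so that $v=V_0(0)$ points upwards. Thus $w_1,w_2=(\mp10,0)$. We have $|F_0(0)|\leq1+\Lambda$, and $|\nabla^2F_0|\leq\Lambda$ and $|F-F_0|\le\Lambda$ on $B(0,20)$. So on this disc,
\[
|F_0(y)-v\cdot y|\leq C\Lambda\, ,\qquad|\nabla F_0(y)-v|\leq C\Lambda\, ,\qquad|F(y)-v\cdot y|\leq C\Lambda\, .
\]
This shows that both points are seeds, and that $\pm F\geq40$ on $\Omega^\pm=B(0,20)\cap\{\pm y_2\geq1/10\}$.

Let $E_1,E_2$ be the sets given by Lemma \ref{l.cantor} for the two seeds, and let $x_i\in E_i$. The disc of sign $\pm$ attached to $x_i$ by that lemma does not fit in the strip $|y_2|<1/10$, and it does not meet $\Omega^\mp$. So it contains a point $y_i^\pm\in\Omega^\pm$. Define $\Gamma^\pm$ by following the path of Lemma \ref{l.cantor} from $x_1$ to $y_1^\pm$, then the segment $[y_1^\pm,y_2^\pm]$, then the path of Lemma \ref{l.cantor} from $y_2^\pm$ to $x_2$. The inequality of Definition \ref{d.gate} holds on each piece.

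The closed curve formed by $\Gamma^+$ and $\Gamma^-$ consists of four arcs. In cyclic order, they lie in the half-planes $\{y_1\leq-7\}$, $\{y_2\geq1/10\}$, $\{y_1\geq7\}$ and $\{y_2\leq-1/10\}$. It therefore winds once around each point of $B(0,1/10)$.
\end{proof}

\subsection{Proof of Theorem \ref{t.lower}}

\begin{proof}[Proof of Theorem \ref{t.lower}]
By \eqref{e.N}, we may assume that $(\ln N)/\ell\geq D(2+\delta)$. Let $T$ be a large integer and $\mathcal T$ the set of multiples of $\lceil1/\eps\rceil$ in $[T/4,T/2]$, so that $n=|\mathcal T|\geq\eps T/5$. Call a point $x$ \emph{bad} if $|F(x)|\leq e^{-(H-\eps)T}$ and, for each $t\in\mathcal T$, one of the following occurs:
\begin{enumerate}
\item $|V_t(x)|<2R$;
\item $Q_t(x,20)+\eps|V_t(x)|>\Lambda$;
\item $(w_1(x,t),t)$ and $(w_2(x,t),t)$ are seeds, and one of them is not fertile.
\end{enumerate}
If $x$ is bad, the same alternative occurs at all times of some set $S\subset\mathcal T$ with $|S|\geq n/3$. Fix $x$ and $S$.

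The first alternative occurs on all of $S$ with probability at most $(C\Lambda^{-2})^{|S|}$. This follows from the Markov property, since over a time at least $1/\eps$ the transition density of $V$ is at most $C\eps$. The second occurs on all of $S$ with probability at most $e^{(C-\Lambda)|S|}$, by \eqref{e.many}. Neither event depends on $\xi$, so the condition on $F(x)$ brings a further factor $e^{-(H-\eps)T}$.

For the third alternative, consider the disjoint regions
\[
A_t=\big\{y:2e^{-t}\leq|y-x|\leq20e^{-t}\big\}\times[t,\infty)\, ,\qquad t\in\mathcal T\, .
\]
Condition on $\xi$ and on the noise outside their union. This determines $F(x)$, which involves only the cone $|y-x|\leq e^{-u}$. For each $t\in\mathcal T$, it also determines $F_t$ on $B(x,20e^{-t})$. Indeed, that field involves only points with $u<t$ and $|y-x|\leq20e^{-t}+e^{-u}$, and none of these lies in a region $A_{t'}$ with $t'\in\mathcal T$. By \eqref{e.local}, the third alternative at time $t$ then depends only on the noise in $A_t$. So these events are conditionally independent, and each has conditional probability at most $2q$ by Lemma \ref{l.fertile}.

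Altogether, for some $\beta=o(1)$,
\[
\prob[x\text{ is bad}]\leq3\cdot2^n\beta^{n/3}e^{-(H-\eps)T}\leq e^{-(H+2\eps)T}\, .
\]
So the expected number of bad points in $e^{-T}\Z^2\cap B(0,2)$ is at most $Ce^{(1-\eps)T}$. By the Borel--Cantelli lemma, almost surely this number is at most $e^{(1-\eps/2)T}$ for all large $T$.

On this event, let $\calC\subset\overline B(0,1)\cap\{F=0\}$ be a continuum, of diameter $r$. For large $T$, at least $cre^T$ points of $e^{-T}\Z^2$ lie within distance $e^{-T}$ of $\calC$. One of them, say $x$, is not bad. By H\"older continuity,
\[
|F(x)|\leq e^{-(H-\eps)T}\leq e^{-HT/2}\, .
\]
So there is $t\in\mathcal T$ at which none of the three alternatives occurs, and Lemma \ref{l.gate} gives a $D(2+\delta)$-gate with center $x$ and size $e^{-t}\leq e^{-T/4}$. For large $T$ we have $e^{-T}<e^{-t}/10$ and $40e^{-t}<r$, so $\calC$ crosses this gate.
\end{proof}

\end{document}
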